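\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Reachable states of KdV]{The reachable states of the Korteweg-de Vries equation controlled from the left endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the states of the Korteweg-de Vries equation on a bounded interval that can be reached from rest by a Dirichlet control at the left endpoint. For the linear equation with $H^{1/3}$ controls, they are exactly the functions in the Hardy-Smirnov space of a regular hexagon that satisfy the compatibility conditions at the other endpoint. The same description holds for the nonlinear equation near the origin, with no loss of domain or regularity. For controls of any size the state is meromorphic in the hexagon, and poles do occur. The proofs place three Duhamel boundary forcing operators at the tips of a star graph in the complex plane.
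\end{abstract}
\maketitle

\section{Introduction}
When a boundary control acts through a smoothing equation, most states cannot be reached, and a basic problem of control theory is to identify those that can. We refer to \cite{Tucsnak} for a survey. For the heat equation on an interval the question goes back to Fattorini and Russell \cite{FR}. After the works \cite{MRR,DE,HKT,Orsoni,KNT}, Hartmann and Orsoni \cite{HO} proved that the reachable space is the Bergman space of a square. Perturbed and multidimensional heat equations are studied in \cite{ELT,SW,ETS}, and the extension of this theory to other equations is proposed in \cite{ETS}.

The Korteweg-de Vries (KdV) equation on an interval raises the same question when the control is the value of the solution at the left endpoint. With a Neumann control on the right, the linear equation is exactly controllable in $L^2$ except at critical lengths \cite{Rosier97}. The left control, which models a wavemaker, produces states that are smooth in the interior. Null controllability and local controllability to trajectories were obtained in this case by Rosier \cite{Rosier04} and by Glass and Guerrero \cite{GG}.

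\subsection{Previous works on the reachable states of KdV}
Martin, Rivas, Rosier and Rouchon \cite{MRRR} considered $y_t+y_{xxx}+ay_x=0$ on $(-1,0)$, with $a\ge0$. They showed that a state satisfying the compatibility conditions at $0$ is reachable if it is holomorphic in a disc $|z|<R$ with $R>e^{1/(3e)}(1+a)^{1/3}$. They also suggested that every reachable state should extend holomorphically to some open set \cite[Remark 1.1]{MRRR}. For the nonlinear equation, Laurent, Rivas and Rosier \cite{LRR} proved exact controllability among small compatible states that are holomorphic in a sufficiently large disc.

These are sufficient conditions. We know of no characterization of the reachable states, even for the Airy equation, and giving one is the purpose of this paper.

\subsection{Formulation of the problem}
Let $L,T>0$, $a\in\R$, $\nu\in\{0,1\}$ and $I=(-L,0)$. For a real control $h$ we consider
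\begin{equation}\label{KDV}
\begin{cases}
y_t+y_{xxx}+ay_x+\nu yy_x=0,&(x,t)\in I\times(0,T),\\
y(-L,t)=h(t),\quad y(0,t)=y_x(0,t)=0,&t\in(0,T),\\
y(x,0)=0,&x\in I.
\end{cases}
\end{equation}
Controls in $H^{1/3}(0,T)$ correspond to solutions in
\[
X_T=C([0,T];L^2(I))\cap L^2(0,T;H^1(I)).
\]
When $\nu=0$ we also allow $h\in L^2(0,T)$. The solution is then defined by density and lies in $C([0,T];H^{-1}(I))$, as the proof will show. The problem is to describe the set of final states $y(\cdot,T)$.

\subsection{Choice of the target space}
Put $\omega=e^{2\pi i/3}$ and $\ell=\sqrt3L/2$. The set
\[
\Omega=\{z\in\C;\ |\Im(\omega^jz)|<\ell\ \text{ for } j=0,1,2\}
\]
is the regular hexagon with center $0$ and a vertex at $-L$.

\begin{figure}[htp]
\centering
\begin{tikzpicture}[scale=1.6]
\draw (0:1)--(60:1)--(120:1)--(180:1)--(240:1)--(300:1)--cycle;
\draw[very thick] (180:1)--(0,0);
\draw[dashed] (0,0)--(60:1);
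\draw[dashed] (0,0)--(300:1);
\foreach \t in {60,180,300} \fill (\t:1) circle[radius=1pt];
\node[left] at (180:1) {$-L$};
\node[right] at (60:1) {$\ -L\omega^2$};
\node[right] at (300:1) {$\ -L\omega$};
\node[right] at (0,0) {$0$};
\node[above] at (-0.5,0) {$I$};
\end{tikzpicture}
\caption{The hexagon $\Omega$ and the star graph that contains $I$}
\end{figure}

\begin{definition}
The Hardy-Smirnov space $E^2(\Omega)$ consists of the holomorphic functions on $\Omega$ with $\sup_{0<\theta<1}\int_{\partial\Omega}|f(\theta z)|^2|dz|<\infty$. Its norm is the $L^2(\partial\Omega)$ norm of the boundary values. We denote by $E_1$ the real Hilbert space of its elements that are real on $I$. We put $E_0=\{f';\ f\in E_1\}$, normed by the primitive that vanishes at $0$.
\end{definition}

The equation expresses time derivatives through space derivatives: $\partial_t^ny=P_n[y]$, where $P_0[f]=f$ and
\[
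P_{n+1}[f]=\frac{d}{d\epsilon}\Big|_{\epsilon=0}P_n\big[f-\epsilon(f'''+af'+\nu ff')\big].
\]
For $\nu=0$ this is $P_n[f]=(-\partial_x^3-a\partial_x)^nf$.

\begin{definition}
A holomorphic function $f$ on $\Omega$ is compatible, written $f\in\mathcal C_\nu$, if
\begin{equation}\label{comp}
P_n[f](0)=(P_n[f])'(0)=0\quad\text{for all } n\ge0.
\end{equation}
\end{definition}

We will also use the projection $\Pi f(z)=\frac13\sum_{j=0}^2\omega^jf(\omega^jz)$. It keeps the powers $z^{3n+2}$ of the Taylor series and is bounded on $E_0$ and $E_1$.

\subsection{Principal results}
Holomorphic functions on $\Omega$ are identified with their restrictions to $I$.

\begin{theorem}\label{th1}
Let $L,T>0$ and $a\in\R$.
\begin{itemize}
\item[(i)] Let $\nu=0$ and $k\in\{0,1\}$. The map $h\mapsto y(\cdot,T)$ is bounded from $H^{k/3}(0,T)$ to $E_k$, and its range is exactly $E_k\cap\mathcal C_0$.
\item[(ii)] Let $\nu=1$. There are $\delta,C>0$ with the following properties.
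\begin{itemize}
\item[(a)] If $\|h\|_{H^{1/3}(0,T)}\le\delta$, then the solution exists on $[0,T]$, $y(\cdot,T)\in E_1\cap\mathcal C_1$, and $\|y(\cdot,T)\|_{E_1}\le C\|h\|_{H^{1/3}(0,T)}$.
\item[(b)] If $f\in E_1\cap\mathcal C_1$ and $\|f\|_{E_1}\le\delta$, then $f=y(\cdot,T)$ for a control with $\|h\|_{H^{1/3}(0,T)}\le C\|f\|_{E_1}$.
\item[(c)] Near $0$, the set $E_1\cap\mathcal C_1$ is the graph of an analytic map over $\Pi E_1$.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{remark}
The hexagon does not depend on $a$, $\nu$ or $T$, and no length is exceptional. For $a=\nu=0$, condition \eqref{comp} reads $f(\omega z)=\omega^2f(z)$. In that case $x^2/(x^6+r^6)$, with $r>0$, is reachable by an $H^{1/3}$ control if and only if $r>\sqrt3L/2$, and by an $L^2$ control if and only if $r\ge\sqrt3L/2$. In particular, the Taylor series at $0$ of a reachable state need not converge on all of $I$.
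\end{remark}

The second theorem has no smallness assumption.

\begin{theorem}\label{th2}
Let $\nu=1$, $L>0$ and $a\in\R$.
\begin{itemize}
\item[(i)] If $y\in X_T$ solves \eqref{KDV} with $h\in H^{1/3}(0,T)$, then $y(\cdot,T)$ extends meromorphically to $\Omega$. More precisely, $y(\cdot,T)=12(D'/D)'$, where $D$ is holomorphic in $\Omega$ and has no zero on $(-L,0]$.
\item[(ii)] For some $T>0$ and some smooth control, this extension has a pole in $\Omega$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) shows that smallness cannot in general be dropped from Theorem \ref{th1}(ii)(a). For large controls we obtain only a necessary condition. We do not decide which meromorphic states are reachable.
\end{remark}

Since $\Omega$ is inscribed in the disc of radius $L$, we also improve the radii of \cite{MRRR,LRR} for targets reached from rest, while keeping Gevrey controls.

\begin{corollary}\label{cor}
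Let $R>L$, and let $f\in\mathcal C_\nu$ be real on $I$ and extend to a bounded holomorphic function on $|z|<R$. If $\nu=1$, assume that its supremum there is sufficiently small. Then $f$ is reached at time $T$ by a control of Gevrey class $3$.
\end{corollary}

Our starting point is Cavalcante's treatment of KdV on a star graph \cite{Cav}. There the solution is built from the boundary forcing operators of Colliander and Kenig \cite{CK} and Holmer \cite{Holmer}, and the vertex conditions become a matrix equation for the unknown forcing functions. We regard $I$ as one edge of the complex star graph with tips $-L\omega^j$ and put one forcing operator at each tip. Each operator is holomorphic in a sector of opening $2\pi/3$, and the three sectors intersect in $\Omega$. The conditions at the vertex $0$ give a Vandermonde system, which leaves one free function.

We take this function to be $y_{xx}(0,\cdot)$, the flat output of \cite{MRRR}. As in \cite{LRR}, the nonlinear equation is then solved with $x$ as the evolution variable. The new point is that the exact decay rate of the forcing operators at a point $z$ is a subadditive function of the time frequency for every $z\in\overline\Omega$. The nonlinearity therefore costs no part of the hexagon.

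Several other ideas are borrowed. Exponential Fourier weights go back to Foias and Temam \cite{FT}. Decompositions of Smirnov functions are used for the heat equation in \cite{HKT,Orsoni}, and the link between reachability and sharp Gevrey interpolation appears in \cite{DL}. Theorem \ref{th2} uses the Gardner transformation \cite{MGK}, Simon's $A$-amplitude \cite{Simon}, and its relation with the Gelfand-Levitan equation \cite{GL,Remling}. The closest result known to us is that of Domrin \cite{Domrin}, on the meromorphic extension of solutions that are holomorphic in both $x$ and $t$. Our solutions are not analytic in $t$.

\subsection{Organization of this paper}
Section \ref{s2} collects notation and preliminary facts. Section \ref{s3} treats the forcing operators and Section \ref{s4} the inhomogeneous terms. Theorem \ref{th1}, Theorem \ref{th2} and Corollary \ref{cor} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

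\section{Preliminaries}\label{s2}

\subsection{Notations}
For $\tau\in\R$ we write
\[
s=1+i\tau,\qquad \xi=\tau^{1/3}\in\R,\qquad \rho=(1+|\tau|)^{1/3},\qquad \wt u(\tau)=\int_\R e^{-st}u(t)\,dt.
\]
A \emph{cutoff} is a compactly supported function $\chi:\R\to[0,1]$ of Gevrey class $2$. The Fourier transforms of $e^{\pm t}\chi$ are then $O(e^{-c|\tau|^{1/2}})$. Implicit constants may depend on $a,L,T$ and the cutoffs. Complex integrals are taken along segments.

Define
\[
N(z,\tau)=\max_{j}\Re(i\xi\omega^jz),\qquad w_z(\tau)=\ell|\xi|-N(z,\tau).
\]
The function $N$ is subadditive and positively homogeneous in $z$, and $0\le N\le|z||\xi|$. In particular,
\begin{equation}\label{ray}
w_z(\tau)+N((1-\theta)z,\tau)=w_{\theta z}(\tau),\qquad0\le\theta\le1.
\end{equation}
For $z\in\overline\Omega$ we have
\begin{equation}\label{wz}
w_z(\tau)=d_+(z)\tau_+^{1/3}+d_-(z)\tau_-^{1/3},\qquad \operatorname{dist}(z,\partial\Omega)\le d_\pm(z)\le\ell.
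\end{equation}
For $x\in\overline I$ this becomes $w_x=\frac{\sqrt3}2(x+L)|\xi|$.

\subsection{Function spaces}
A \emph{weight} is a continuous subadditive function $w$ of $\tau$ with $0\le w\le\ell|\xi|$. Since $\tau_+^{1/3}$ and $\tau_-^{1/3}$ are subadditive, \eqref{wz} shows that $w_z$ is a weight for every $z\in\overline\Omega$. Put
\[
\|u\|_{r,w}=\|\rho^re^w\wt u\|_{L^2},\qquad |u|_w=\|e^w\wt u\|_{L^1}.
\]
Thus $\|\cdot\|_{1,0}$ is the norm of $\mathcal X=e^tH^{1/3}(\R)$. For $k\in\{0,1\}$, let $\G_k$ be the space of real functions $\varphi$ with $\|\varphi\|_{\G_k}=\|\varphi\|_{k-2,w_0}<\infty$. Let $\Z$ be the Banach space of continuous maps $u:\overline\Omega\to\mathcal X$, holomorphic in $\Omega$, such that
\[
\|u\|_\Z=\sup_{z\in\overline\Omega}\|u(z)\|_{1,w_z}<\infty.
\]
By \eqref{wz}, its elements are smooth functions on $\Omega\times\R$.

\begin{lemma}\label{product}
Let $\chi$ be a cutoff. Uniformly over all weights $w$,
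\[
\|\chi uv\|_{1/2,w}+\|\rho^{-1}e^w\wt{\chi uv}\|_{L^1}\lesssim\|u\|_{1,w}\|v\|_{1,w},\qquad |\chi uv|_w\lesssim|u|_w|v|_w.
\]
\end{lemma}
\begin{proof}
Write $e^{-t}\chi uv=(e^t\chi)(e^{-t}u)(e^{-t}v)$. By subadditivity, $e^w|\wt{\chi uv}|\le\mu*U*V$, where $U=e^w|\wt u|$, $V=e^w|\wt v|$, and $\mu$ is rapidly decreasing and independent of $w$. Convolution with $\mu$ is bounded on $L^1$ and $L^2$ with polynomial weights, so it suffices to estimate $U*V$.

The first term is controlled by the Sobolev product rule $H^{1/3}\cdot H^{1/3}\subset H^{1/6}$. For the second we need the kernel $|\tau_1\tau_2(\tau_1+\tau_2)|^{-1/3}$ to define a bounded operator on $L^2(\R)$. This follows from Schur's test with $|\tau|^{-1/2}$, because $\int|\tau|^{-5/6}|1+\tau|^{-1/3}d\tau<\infty$. The last estimate is Young's inequality.
\end{proof}

Let $\mathcal S_k$ be the Hilbert space of functions on the strip $|\Im z|<\ell$ of the form
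\[
U(z)=\int_\R c(\xi)e^{i\xi z}d\xi,\qquad (1+|\xi|)^{k-1}e^{\ell|\xi|}c\in L^2(\R).
\]

\begin{lemma}\label{strips}
Restriction is bounded from $\mathcal S_1$ to $E^2(\Omega)$, and from $E^2(\Omega)$ to $L^2(I)$. Every $f\in E_k$ can be written as $f(z)=\sum_{j=0}^2U_j(\omega^jz)$, where the maps $f\mapsto U_j\in\mathcal S_k$ are linear and bounded.
\end{lemma}
\begin{proof}
By the Paley-Wiener theorem, $\mathcal S_1$ is the sum of the Hardy spaces of the half-planes $\Im z<\ell$ and $\Im z>-\ell$. Arc length on a segment in a half-plane is a Carleson measure with a uniform constant. Hence elements of $\mathcal S_1$ have uniformly bounded $L^2$ norms on all segments in the strip, and they belong to $E^2(\Omega)$.

A function in $E^2(\Omega)$ is the Cauchy integral of its boundary values \cite[Chapter 10]{Duren}. The integral over one side lies in the Hardy space of the half-plane that is bounded by the line of this side and contains $\Omega$. Grouping opposite sides gives the decomposition for $k=1$, and hence the bound in $L^2(I)$. Differentiation gives the case $k=0$.
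\end{proof}

\subsection{The compatibility conditions}

\begin{lemma}\label{formal}
The projection $\Pi$ is injective on $\mathcal C_\nu$. Moreover, let $u$ be smooth on $\Omega\times\R$ and holomorphic in $z$, and suppose that
\begin{equation}\label{side}
u_t+u_{zzz}+au_z+\beta(t)uu_z=0,\qquad (u,u_z,u_{zz})(0,t)=(0,0,\varphi(t)),
\end{equation}
with $\beta,\varphi$ smooth and real. Then:
\begin{itemize}
\item[(a)] $u$ is real for real $z$, and $u(\cdot,t)=0$ for $t\notin\operatorname{supp}\varphi$;
\item[(b)] if $\beta=\nu$ near $T$, then $f=u(\cdot,T)\in\mathcal C_\nu$ and $\varphi^{(n)}(T)=(P_n[f])''(0)$.
\end{itemize}
\end{lemma}
\begin{proof}
The number $(P_n[f])^{(j)}(0)$ equals $(-1)^nf^{(3n+j)}(0)$ plus a polynomial in the derivatives of lower order. So \eqref{comp} determines the Taylor coefficients of orders $3n$ and $3n+1$ from the preceding ones. This proves injectivity.

By induction on $m$, \eqref{side} expresses $\partial_z^mu(0,t)$ as a real polynomial without constant term in the derivatives of $\varphi$ at $t$. This gives (a). Part (b) follows from $\partial_t^nu=P_n[u]$.
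\end{proof}

\subsection{The initial-boundary value problem}
We use the following result of Bona, Sun and Zhang \cite{BSZ}. It is stated there for $a=L=1$. The general case follows by scaling and by treating the first-order term as a source.

\begin{lemma}\label{ibvp}
For $y_0\in L^2(I)$, $h\in H^{1/3}(0,T)$ and $F\in L^1(0,T;L^2(I))$, the equation $y_t+y_{xxx}+ay_x=F$, with initial value $y_0$ and the boundary conditions of \eqref{KDV}, has a unique mild solution in $X_T$. It depends linearly and continuously on the data and is a limit of classical solutions. Its $L^2$ norm is nonincreasing when $h=F=0$. Also, $\|uv_x\|_{L^1(0,T;L^2)}\lesssim(T^{1/4}+T^{1/2})\|u\|_{X_T}\|v\|_{X_T}$.
\end{lemma}

The usual contraction argument then applies to $F=-\beta(t)yy_x$, uniformly in $0\le\beta\le1$. It gives uniqueness in $X_T$, local existence for all data, and existence on a prescribed time interval, with a linear bound, for small data.

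Suppose that $y_0=0$ and that $h,F$ have compact support in $t\ge0$. Extend $y$ by zero to $t<0$. By approximation with classical solutions, for every $\tau$,
\begin{equation}\label{bvp}
\wt y'''+a\wt y'+s\wt y=\wt F,\qquad \wt y(-L)=\wt h,\qquad \wt y(0)=\wt y'(0)=0.
\end{equation}

\section{The linear version}\label{s3}

\subsection{Boundary forcing operators on a complex star graph}
Let first $a=0$. For $x\ge0$, the forcing operator $\mathcal V$ of \cite{CK,Holmer,Cav} is given by $\wt{\mathcal V\gamma}(x,\tau)=e^{-s^{1/3}x}\wt\gamma(\tau)$. This formula is holomorphic in the sector $|\arg x|<\pi/3$. Therefore
\[
u(z,t)=\sum_{j=0}^2\mathcal V\gamma_j(L+\omega^jz,t)
\]
solves the Airy equation in $\Omega$. Its transform is $\sum_jc_je^{\mu_jz}$, with $\mu_j=-\omega^js^{1/3}$ and $c_j=e^{-Ls^{1/3}}\wt\gamma_j$.

For general $a$ we use the same expression, with the roots $\mu_j$ of $\mu^3+a\mu+s=0$. The vertex conditions in \eqref{side} become
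\[
\begin{bmatrix}1&1&1\\ \mu_0&\mu_1&\mu_2\\ \mu_0^2&\mu_1^2&\mu_2^2\end{bmatrix}
\begin{bmatrix}c_0\\c_1\\c_2\end{bmatrix}=
\begin{bmatrix}0\\0\\ \wt\varphi\end{bmatrix}.
\]
Inverting this matrix leads to the operator $\W=\W_a$ defined by
\begin{equation}\label{W}
\wt{\W\varphi}(z,\tau)=g(z,\tau)\wt\varphi(\tau),\qquad g(z,\tau)=\sum_{j=0}^2\frac{e^{\mu_jz}}{3\mu_j^2+a}.
\end{equation}
Whether or not the roots are simple, $g$ is defined as the entire solution of $g'''+ag'+sg=0$ with $(g,g',g'')(0)=(0,0,1)$. We write $\partial_z^{-1}$ for the primitive that vanishes at $0$.

\begin{lemma}\label{gest}
For $|z|\le2L$ and $m=0,1,2$,
\begin{equation}\label{g1}
|\partial_z^mg(z,\tau)|\lesssim\rho^{m-2}e^{N(z,\tau)},\qquad |g(-L,\tau)|\gtrsim\rho^{-2}e^{\ell|\xi|}.
\end{equation}
For $z\in\overline\Omega$, $|\tau|\ge1$ and $m=-1,0$,
\begin{equation}\label{g2}
\partial_z^mg(z,\tau)=\frac13\sum_{j=0}^2(i\xi\omega^j)^{m-2}e^{i\xi\omega^jz}+O(\rho^{m-3}e^{\ell|\xi|}).
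\end{equation}
\end{lemma}
\begin{proof}
For large $|\tau|$ the roots can be labeled so that $\mu_j=i\xi\omega^j+O(\rho^{-1})$. Then \eqref{W} gives the upper bound and \eqref{g2}. The real parts of the roots are $0$ and $\pm\frac{\sqrt3}2|\xi|$, up to $O(\rho^{-1})$. Thus a single term dominates at $z=-L$, which gives the lower bound.

For bounded $\tau$ we only have to check that $g(-L,\tau)\neq0$. Otherwise, multiplying the equation by $\bar g$ and taking the real part of the integral over $I$ would give $\int_I|g|^2+\frac12|g'(-L)|^2=0$. This contradicts $g''(0)=1$.
\end{proof}

For $\varphi\in\G_k$, it follows from \eqref{g1} and \eqref{wz} that $\W\varphi$ is smooth on $\Omega\times\R$, is holomorphic in $z$, and solves \eqref{side} with $\beta=0$.

\begin{lemma}\label{traces}
Let $k\in\{0,1\}$.
\begin{itemize}
\item[(a)] \textbf{(time traces)} The map $z\mapsto\W\varphi(z)$ is continuous from $\overline\Omega$ to $e^tH^{k/3}(\R)$, and $\varphi\mapsto\W\varphi(-L)$ is an isomorphism from $\G_k$ onto the real functions of this space. Moreover, $\W:\G_1\to\Z$ is bounded.
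\item[(b)] \textbf{(space traces)} We have $\W\varphi\in C(\R_t;E_k)$ and $\|\W\varphi(\cdot,t)\|_{E_k}\lesssim e^t\|\varphi\|_{\G_k}$. The operator $\varphi\mapsto(\W_a-\W_0)\varphi(\cdot,T)$ is compact from $\G_k$ to $E_k$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{g1} and dominated convergence. For (b), insert \eqref{g2} into
\[
\partial_z^{k-1}\W\varphi(z,t)=\frac1{2\pi}\int e^{st}\partial_z^{k-1}g(z,\tau)\wt\varphi(\tau)\,d\tau.
\]
After the substitution $\tau=\xi^3$, the principal part is a linear combination of the functions $U_t(\omega^jz)$, where
\[
U_t(z)=e^t\int_{|\xi|\ge1}e^{i\xi z+i\xi^3t}\xi^{k-1}\wt\varphi(\xi^3)\,d\xi.
\]
This is continuous in $t$ with values in $\mathcal S_1$, has norm $\lesssim e^t\|\varphi\|_{\G_k}$, and does not depend on $a$. Lemma \ref{strips} applies to it.

The remainder, in which we include $|\tau|\le1$, acts on $\rho^{k-2}e^{w_0}\wt\varphi\in L^2$ through a kernel that is entire in $z$ and $O(e^t\rho^{-2})$ on $\overline\Omega$. Since $\rho^{-2}\in L^2(\R)$, it produces functions that are continuous on $\overline\Omega\times\R$, and it is a Hilbert-Schmidt operator into $L^2(\partial\Omega)$.
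\end{proof}

\subsection{A right inverse for the final trace}

\begin{lemma}\label{inverse}
There is a bounded linear operator $S:\Pi E_k\to\G_k$ such that $\operatorname{supp}Sf\subset(0,2T)$ and $\Pi(\W Sf)(\cdot,T)=f$.
\end{lemma}
\begin{proof}
Let $f\in\Pi E_k$. By Lemma \ref{strips}, $f=\Pi U$ with $U=\sum_j\omega^{2j}U_j\in\mathcal S_k$. Let $c$ be the density of $U$, and put
\[
\varphi_0(t)=-\int\xi^2c(\xi)e^{i\xi^3(t-T)}d\xi=-\frac13\int c(\tau^{1/3})e^{i\tau(t-T)}d\tau.
\]
Then
\begin{equation}\label{jet}
\varphi_0^{(n)}(T)=(-1)^nU^{(3n+2)}(0)=(-1)^nf^{(3n+2)}(0)\in\R,
\end{equation}
and $\|\rho^{k-2}e^{w_0}c(\tau^{1/3})\|_{L^2_\tau}\lesssim\|U\|_{\mathcal S_k}$. Choose a cutoff $\eta$ supported in $(0,2T)$ and equal to $1$ near $T$, and set $S_0f=\eta\Re\varphi_0$. Since $w_0$ is even and subadditive, $S_0$ is bounded into $\G_k$.

Write $R_a\varphi=\Pi(\W_a\varphi)(\cdot,T)$. By \eqref{jet} and Lemma \ref{formal}(b), $R_0S_0$ is the identity. By Lemma \ref{traces}(b), $R_aS_0$ is then a compact perturbation of the identity.

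Suppose that $R_aS_0f=0$. The function $(\W_aS_0f)(\cdot,T)$ lies in $\mathcal C_0$ and has zero projection, so it vanishes. Lemma \ref{formal}(b) shows that $S_0f$ vanishes to infinite order at $T$, and \eqref{jet} gives $f=0$. By the Fredholm alternative we may take $S=S_0(R_aS_0)^{-1}$.
\end{proof}

\section{The inhomogeneous solution operators}\label{s4}
Throughout this section $\chi$ is a fixed cutoff.

\subsection{The operator on the hexagon}
Define
\[
\wt{\B(u,v)}(z,\tau)=-\frac12\int_0^zg'(z-\zeta,\tau)\,\wt{\chi uv}(\zeta,\tau)\,d\zeta.
\]

\begin{lemma}\label{Best}
If $u,v\in\Z$, then $B=\B(u,v)$ belongs to $\Z$ and
\[
\|B\|_\Z+\sup_{z\in\Omega}\|\partial_zB(z)\|_{0,0}+\sup_{\Omega\times\R}e^{-t}|B(z,t)|\lesssim\|u\|_\Z\|v\|_\Z.
\]
The estimate of the first term also holds for functions defined only on $\overline I$, with all suprema taken over $\overline I$.
\end{lemma}
\begin{proof}
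By \eqref{g1} and \eqref{ray},
\[
e^{w_z}|\wt B(z,\tau)|\lesssim|z|\rho^{-1}\int_0^1e^{w_{\theta z}}|\wt{\chi uv}(\theta z,\tau)|\,d\theta.
\]
Lemma \ref{product} now bounds $\|B(z)\|_{3/2,w_z}$ and $\|\wt B(z)\|_{L^1}$. The truncations of $B$ to bounded sets of frequencies are continuous on $\overline\Omega$ and holomorphic in $\Omega$. They converge uniformly in $\mathcal X$, because of the extra factor $\rho^{1/2}$. Hence $B\in\Z$. Finally, $g'(0)=0$, so $\partial_zB$ is obtained by replacing $g'$ with $g''$. This costs one factor $\rho$.
\end{proof}

\subsection{The operator on the interval}
Since $g(-L)\ne0$, problem \eqref{bvp} has a unique solution. If $\wt F=-\frac12Q'$ with $Q\in H^1(I)$ and $Q(0)=0$, variation of constants and an integration by parts give
\begin{align}
\wt y(x)&=g(x)\wt\varphi-\frac12\int_0^xg'(x-x')Q(x')\,dx',\label{volterra}\\
\wt\varphi&=\frac1{g(-L)}\Big(\wt h-\frac12\int_Ig'(-L-x')Q(x')\,dx'\Big).\label{phi}
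\end{align}
Equivalently,
\begin{equation}\label{green}
\wt y(x)=\frac{g(x)}{g(-L)}\wt h+\int_I\Gamma(x,x')Q(x')\,dx',
\end{equation}
where
\[
2\Gamma(x,x')=\mathbf 1_{x'>x}\,g'(x-x')-\frac{g(x)g'(-L-x')}{g(-L)}.
\]
Define $y^h$ and $\K$ by $\wt{y^h}(x)=g(x)\wt h/g(-L)$ and $\wt{\K(u,v)}(x)=\int_I\Gamma(x,x')\wt{\chi uv}(x')\,dx'$. For a continuous subadditive function $m(\tau)$ with $0\le m\le|\xi|$, and for $u\in C(\overline I;\mathcal X)$, put
\[
\|u\|_{(m)}=\sup_{x\in\overline I}\|u(x)\|_{1,\frac{\sqrt3}2(x+L)m}.
\]
Let $\pi_\Lambda$ be the multiplier that restricts $\wt u$ to $|\tau|>\Lambda$.

\begin{lemma}\label{Kest}
With $b=\frac{\sqrt3}2|\xi|$, we have $|\Gamma(x,x')|\lesssim\rho^{-1}e^{-b(x-x')_+}$. Consequently, uniformly in $m$ and $\Lambda\ge1$,
\[
\|y^h\|_{(m)}\lesssim\|h\|_{\mathcal X},\qquad
\|\K(u,v)\|_{(m)}+\Lambda^{1/6}\|\pi_\Lambda\K(u,v)\|_{(m)}\lesssim\|u\|_{(m)}\|v\|_{(m)}.
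\]
\end{lemma}
\begin{proof}
If $x'\le x$ or if $\tau$ is bounded, the estimate of $\Gamma$ follows from \eqref{g1}. Otherwise, let $\mu$ be the root with $\Re\mu=-b+O(\rho^{-1})$, and let $c=(3\mu^2+a)^{-1}$. On $\overline I$ we have $g=c(e^{\mu x}+O(1))$ and $g'=c\mu(e^{\mu x}+O(1))$. Therefore
\[
\frac{g(x)g'(-L-x')}{g(-L)}=c\mu\Big(e^{\mu(x-x')}+O\big(e^{-b(x+L)}+e^{bx'}+e^{-b(x-x'+L)}\big)\Big).
\]
The error is $O(1)$, and the principal term cancels with that of $g'(x-x')$. Since $c\mu=O(\rho^{-1})$, this proves the estimate of $\Gamma$.

The remaining bounds follow from \eqref{g1}, Lemma \ref{product} and the inequality $\frac{\sqrt3}2(x-x')m\le b(x-x')_+$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s5}
The proof has five steps. A given control is always extended, by a bounded linear operator, to an element of $H^{k/3}(\R)$ supported in $[0,T+1]$. This is possible because $k/3<1/2$.

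\medskip
\textbf{Step 1. The linear equation.}

Let $\nu=0$ and $h\in H^{1/3}$. By \eqref{bvp}, $y=\W\varphi$ with $\wt\varphi=\wt h/g(-L)$. Lemma \ref{traces} gives $\|y\|_{C([0,T];E_k)}\lesssim\|h\|_{H^{k/3}}$ for $k=0,1$. By Lemma \ref{strips}, $E_0$ embeds in $H^{-1}(I)$. So the solution map and this formula extend to $h\in L^2$. Lemma \ref{formal}(b) shows that $y(\cdot,T)\in\mathcal C_0$.

Conversely, let $f\in E_k\cap\mathcal C_0$ and $u=\W S\Pi f$. By Lemmas \ref{formal}(a) and \ref{traces}(a), $h=u(-L)$ is a real element of $H^{k/3}(\R)$ supported in $(0,2T)$. By the preceding paragraph, $u$ is the solution with this control. The compatible functions $u(\cdot,T)$ and $f$ have the same projection, so they are equal. This proves (i).

\medskip
\textbf{Step 2. Nonlinear solutions on the hexagon.}

From now on $\nu=1$. Fix a cutoff $\chi$ equal to $1$ on $[0,2T]$. By Lemmas \ref{traces} and \ref{Best}, for small $\varphi\in\G_1$ the equation
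\begin{equation}\label{fixed}
u=\W\varphi+\B(u,u)
\end{equation}
has a unique small solution $u=Y(\varphi)\in\Z$. It is analytic in $\varphi$ and satisfies $\|u\|_\Z\lesssim\|\varphi\|_{\G_1}$. Bounded holomorphic functions belong to $E^2(\Omega)$, so the same lemmas show that $\varphi\mapsto Y(\varphi)(\cdot,T)$ is analytic with values in $E^2(\Omega)$, and
\begin{equation}\label{quad}
\|Y(\varphi)(\cdot,T)-\W\varphi(\cdot,T)\|_{E^2(\Omega)}\lesssim\|\varphi\|_{\G_1}^2.
\end{equation}

Since $u(0,t)=0$, an integration by parts gives
\[
\wt{\B(u,u)}(z)=-\int_0^zg(z-\zeta)\wt{\chi uu_z}(\zeta)\,d\zeta.
\]
Hence $u$ solves \eqref{side} with $\beta=\chi$. By Lemma \ref{formal}, $u(\cdot,T)\in E_1\cap\mathcal C_1$.

\medskip
\textbf{Step 3. Time regularity of solutions of any size.}

Let $y\in X_T$ solve \eqref{KDV}. We continue $y$ to all $t\ge0$ as a solution of
\[
y_t+y_{xxx}+ay_x+\chi yy_x=0,
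\]
with the extended control, and we put $y=0$ for $t<0$. If $h$ is small, we use the cutoff of Step 2. In general, local existence from time $T$ holds on an interval $[T,T+2\epsilon]$ that does not depend on $\chi$. We then take $\chi=1$ on $[0,T+\epsilon]$ and $\chi=0$ on $[T+2\epsilon,\infty)$.

We claim that
\begin{equation}\label{regular}
\sup_{x\in\overline I}\|y(x)\|_{1,w_x}+\|\varphi\|_{\G_1}<\infty,
\end{equation}
where $\varphi$ is defined by \eqref{phi} with $Q=\wt{\chi y^2}$. We also claim that the left side is $\lesssim\|h\|_{H^{1/3}}$ when $h$ is small.

We have $\chi y^2\in L^2(I\times\R)$, because $\|y^2\|_{L^2(I)}\lesssim\|y\|_{L^2(I)}\|y\|_{H^1(I)}$. By \eqref{green} and the bound on $\Gamma$, $y\in C(\overline I;\mathcal X)$ and
\begin{equation}\label{real}
y=y^h+\K(y,y),\qquad \|y\|_{(0)}\lesssim\|h\|_{\mathcal X}+\|\chi y^2\|_{L^2}.
\end{equation}
If $h$ is small, Lemma \ref{Kest} gives a solution of \eqref{real} with $\|\cdot\|_{(|\xi|)}\lesssim\|h\|_{\mathcal X}$. It equals $y$, by uniqueness of small solutions for the norm $\|\cdot\|_{(0)}$.

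For general $h$, write $y=y_\Lambda+v$ with $v=\pi_\Lambda y$. Then $v$ is a fixed point of
\[
v\mapsto\pi_\Lambda y^h+\pi_\Lambda\K(y_\Lambda+v,y_\Lambda+v).
\]
The function $m=\min(|\tau|/\Lambda,|\xi|)$ is increasing and concave in $|\tau|$, hence subadditive, and $\|y_\Lambda\|_{(m)}\le e^\ell\|y\|_{(0)}$. Put
\[
M=1+e^\ell\|y\|_{(0)}+\|y^h\|_{(|\xi|)},
\]
which does not depend on $\Lambda$. For large $\Lambda$, Lemma \ref{Kest} makes the map a contraction of the closed ball of radius $M$, both for $\|\cdot\|_{(0)}$ and for $\|\cdot\|_{(m)}$. The first ball contains $\pi_\Lambda y$ and also contains the second ball. So the fixed points agree, and $\|y\|_{(m)}<\infty$. Since $m=|\xi|$ for $|\tau|\ge\Lambda^{3/2}$, we get $\|y\|_{(|\xi|)}<\infty$. This is the first term of \eqref{regular}.

Finally, \eqref{phi} and \eqref{g1} give
\[
\rho^{-1}e^{w_0}|\wt\varphi|\lesssim\rho|\wt h|+\int_Ie^{w_{x'}}|\wt{\chi y^2}(x')|\,dx'.
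\]
Thus $\|\varphi\|_{\G_1}\lesssim\|h\|_{\mathcal X}+\|y\|_{(|\xi|)}^2$, and both claims follow.

\medskip
\textbf{Step 4. Proof of (ii)(a).}

Let $h$ be small. By \eqref{volterra} and Step 3, $y$ is a small solution of \eqref{fixed} on $\overline I$, with $\|\varphi\|_{\G_1}\lesssim\|h\|_{H^{1/3}}$. The last assertion of Lemma \ref{Best} gives $y=Y(\varphi)$ on $\overline I$. The conclusion follows from Step 2 and Lemma \ref{traces}(b).

\medskip
\textbf{Step 5. Proof of (ii)(b) and (ii)(c).}

For small $f_2\in\Pi E_1$, put $\Psi(f_2)=\Pi Y(Sf_2)(\cdot,T)$. By \eqref{quad} and Lemma \ref{inverse}, the derivative of $\Psi$ at $0$ is the identity. Hence $\Psi$ has a local analytic inverse.

Let $f\in E_1\cap\mathcal C_1$ be small, and set $u=Y(S\Psi^{-1}(\Pi f))$. Then $u(\cdot,T)$ is compatible and has the same projection as $f$, so $u(\cdot,T)=f$. Thus, near $0$, the analytic map $f_2\mapsto Y(S\Psi^{-1}(f_2))(\cdot,T)$ is the inverse of the restriction of $\Pi$ to $E_1\cap\mathcal C_1$. This proves (c).

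It remains to check that $u$ solves \eqref{KDV}. By Lemma \ref{formal}(a), $u$ is real on $I$ and supported in $0<t<2T$. The control $h=u(-L)$ satisfies $\|h\|_{H^{1/3}}\lesssim\|u\|_\Z\lesssim\|f\|_{E_1}$. By \eqref{g1} and Lemma \ref{Best}, $u_x\in L^2(I\times\R)$. The linear part of $u$ lies in $C(\R;L^2(I))$ by Lemmas \ref{traces} and \ref{strips}, and so does $\B(u,u)$ by bounded convergence. Hence $u\in X_{2T}$.

The transform of $u$ solves \eqref{bvp} with $F=-uu_x$. That problem has only one solution, so $u$ is the mild solution with data $(0,h,F)$. This proves (b). \qed

\section{Proof of Theorem \ref{th2}}\label{s6}
Let $y$, $\chi$ and $\varphi$ be as in Step 3 of Section \ref{s5}, with no smallness assumption. We will replace the product in the equation by a convolution in $z$, which cannot produce a blow-up, and then recover $y$ from a Fredholm determinant.

\medskip
\textbf{Step 1. The solution is analytic in $x$ on $(-L,0]$.}

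Fix $x_0\in(-L,0]$. On a small disc $|z-x_0|\le\epsilon$, consider
\begin{equation}\label{local}
\begin{split}
\wt u(z)={}&g(z)\wt\varphi-\frac12\int_0^{x_0}g'(z-x')\wt{\chi y^2}(x')\,dx'\\
&-\frac12\int_{x_0}^zg'(z-\zeta)\wt{\chi u^2}(\zeta)\,d\zeta.
\end{split}
\end{equation}
We use the norm $\sup_z\|u(z)\|_{1,w}$ with $w=w_{x_0}-|z-x_0||\xi|$. By \eqref{regular}, \eqref{g1} and the subadditivity of $N$, the first two terms are bounded in this norm, uniformly for small $\epsilon$. As in Lemma \ref{Best}, the last term comes from a bilinear map of norm $O(\epsilon)$. So \eqref{local} has a holomorphic solution when $\epsilon$ is small.

By \eqref{volterra} and \eqref{regular}, $y$ solves \eqref{local} on the intersection of the disc with $\overline I$, with a bound independent of $\epsilon$. Hence $y=u$ there for small $\epsilon$. Thus $y$ is smooth, and analytic in $x$. Taking $x_0=0$ gives $y_{xx}(0,\cdot)=\varphi$.

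\medskip
\textbf{Step 2. A formal equation at the vertex.}

For a smooth function $q$, the equation
\begin{equation}\label{riccati}
pv+v^2-v_x=q
\end{equation}
has a unique formal solution $v=\sum_{j\ge0}v_j[q]\,p^{-j-1}$. Each $v_j[q]$ equals $\partial_x^jq$ plus a polynomial in derivatives of lower order. Therefore the numbers $v_j[q](0)$ determine the Taylor series of $q$ at $0$.

Take $q=-y/6$ and $t$ near $T$, and write $\sigma=pv+v^2$. Gardner's identity, which follows by substituting \eqref{riccati}, reads
\[
0=q_t+q_{xxx}+aq_x-6qq_x=(p+2v-\partial_x)(v_t+v_{xxx}+av_x-6\sigma v_x).
\]
The first factor is injective on formal series, as one sees from the highest power of $p$. So the second factor vanishes.

At $x=0$ we have $q=q_x=0$. There \eqref{riccati} gives $v_x=\sigma$, $v_{xx}=(p+2v)\sigma$ and $v_{xxx}=p^2\sigma+6\sigma^2-q_{xx}$. Consequently
\begin{equation}\label{vertex}
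v_t+(p^2+a)(pv+v^2)=-\varphi/6\qquad\text{at }x=0.
\end{equation}
The coefficient of $p^{2-j}$ in \eqref{vertex} determines $v_j$ from $\varphi$ and the preceding coefficients. Hence \eqref{vertex} has only one formal solution of this form.

\medskip
\textbf{Step 3. The Borel transform of $v$ is holomorphic in $\Omega$.}

Write $(u_1\star u_2)(z)=\int_0^zu_1(\zeta)u_2(z-\zeta)\,d\zeta$. We solve
\begin{equation}\label{A}
\wt A=-\tfrac16g\wt\varphi-(g''+ag)\star\wt{\chi\,A\star A}
\end{equation}
by the series $A=\sum_{j\ge1}A_j$, where $A_1=-\frac16\W\varphi$ and
\[
\wt A_j=-(g''+ag)\star\sum_{i=1}^{j-1}\wt{\chi\,A_i\star A_{j-i}}.
\]
Fix $0<\theta<1$. On $\theta\overline\Omega$ use the weights $w'_z=\theta\ell|\xi|-N(z,\tau)$. They satisfy \eqref{ray} and decrease along rays from $0$. By the Cauchy-Schwarz inequality, $|A_1(z)|_{w'_z}\le c_0$ for some $c_0$. Also $|g''+ag|\lesssim e^N$. Lemma \ref{product} and induction now give
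\begin{equation}\label{Aj}
|A_j(z)|_{w'_z}\le n_j\,C^{j-1}c_0^j\,\frac{|z|^{2j-2}}{(2j-2)!},
\end{equation}
where $n_1=1$ and $n_j=\sum_{i=1}^{j-1}n_in_{j-i}$. These are the Catalan numbers, so $n_j\le4^j$ and the series converges for every $c_0$. Since $\theta$ is arbitrary, $A$ is smooth on $\Omega\times\R$ and holomorphic in $z$.

By \eqref{A} we have $A=O(z^2)$, and so $A\star A=O(z^5)$. Two integrations by parts in \eqref{A} show that, for $t$ near $T$,
\[
A_t+(\partial_z^2+a)(A_z+A\star A)=0,\qquad(A,A_z,A_{zz})(0,t)=(0,0,-\varphi/6).
\]
The formal Laplace transform $z^j/j!\mapsto p^{-j-1}$ turns this problem into \eqref{vertex}. Writing from now on $A=A(\cdot,T)$ and $q=q(\cdot,T)$, we conclude that
\begin{equation}\label{match}
A^{(j)}(0)=v_j[q](0)\quad\text{for all }j\ge0.
\end{equation}

\medskip
\textbf{Step 4. Reconstruction of the state.}

The function $\Phi(z)=-\frac12\int_0^{z/2}A$ is holomorphic in $2\Omega$ and is $O(z^3)$. For $z\in\Omega$, let $D(z)=\det(1+\mathbf M_z)$ be the Fredholm determinant of the continuous kernel
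\[
\mathbf M_z(\theta,\theta')=z\big[\Phi(z(\theta+\theta'))-\Phi(z|\theta-\theta'|)\big],\qquad 0\le\theta,\theta'\le1.
\]
The Fredholm series shows that $D$ is holomorphic in $\Omega$, with $D(0)=1$. Put $V=-2(D'/D)'$. We will prove that $V=q$ near $0$.

The kernel $M(x,\alpha)=\Phi(x+\alpha)-\Phi(|x-\alpha|)$ is symmetric and $C^2$. It satisfies $M_{xx}=M_{\alpha\alpha}$ and $M(x,0)=0$. For $0\le\alpha\le x\le x_1$, with $x_1$ small, the Gelfand-Levitan equation
\begin{equation}\label{GLeq}
K(x,\alpha)+M(x,\alpha)+\int_0^xK(x,\alpha')M(\alpha',\alpha)\,d\alpha'=0
\end{equation}
has a unique solution, by a Neumann series. This solution is $C^2$, and $K(x,0)=0$. Now $D(x)$ is the determinant of $1+M$ on $[0,x]$, and its logarithmic derivative is the resolvent kernel at $(x,x)$. In other words $D'(x)/D(x)=-K(x,x)$, so $V=2\frac d{dx}K(x,x)$.

Apply $\partial_x^2-\partial_\alpha^2$ to \eqref{GLeq} and integrate by parts twice. The function $J=K_{xx}-K_{\alpha\alpha}$ satisfies $J+VM+\int_0^xJM=0$, so $J=VK$ by uniqueness. Next differentiate \eqref{GLeq} in $\alpha$ at $\alpha=0$. With $r(x)=2\Phi'(x)=-\frac12A(x/2)$, we have obtained
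\begin{equation}\label{Kid}
K_{xx}-K_{\alpha\alpha}=VK,\qquad K_\alpha(x,0)+r(x)+\int_0^xK(x,\alpha)r(\alpha)\,d\alpha=0.
\end{equation}

For $\kappa=p/2\ge1$, let $\psi_0$ be the bounded solution on $[0,\infty)$ of $-\psi_0''+\kappa^2\psi_0=r\mathbf 1_{[0,x_1]}$ with $\psi_0(0)=1$. Put
\[
\psi(x)=\psi_0(x)+\int_0^xK(x,\alpha)\psi_0(\alpha)\,d\alpha.
\]
Differentiating twice and using \eqref{Kid}, we find $\psi''=(V+\kappa^2)\psi$ on $[0,x_1]$. Moreover $\psi=O(1)$, $\psi'=O(\kappa)$, $\psi(0)=1$, and
\begin{equation}\label{weyl}
\psi'(0)=-\kappa+\int_0^{x_1}r(x)e^{-\kappa x}dx=-\kappa-\int_0^{x_1/2}A(\alpha)e^{-p\alpha}d\alpha.
\end{equation}

Let $v^{[n]}=\sum_{j<n}v_j[V]p^{-j-1}$ and $\psi_1(x)=\exp(-\kappa x-\int_0^xv^{[n]})$. By \eqref{riccati}, $\psi_1''=(V+\kappa^2+O(p^{-n}))\psi_1$. Thus the Wronskian $\psi'\psi_1-\psi\psi_1'$ has derivative $O(p^{-n})$, and it is exponentially small at $x_1$. Evaluating it at $0$ gives
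\[
\psi'(0)+\kappa+v^{[n]}(0)=O(p^{-n})\qquad\text{as }p\to\infty.
\]
Comparing with the expansion of \eqref{weyl} in powers of $1/p$, we get $A^{(j)}(0)=v_j[V](0)$ for all $j$. By \eqref{match}, $V$ and $q$ have the same Taylor series at $0$.

By Step 1 and analytic continuation, $y(\cdot,T)=-6V=12(D'/D)'$ on $(-L,0]$. Every zero of $D$ is a double pole of $V$, so there is none on this interval. This proves (i).

\medskip
\textbf{Step 5. Poles occur.}

We move slowly along stationary solutions. Let $\varphi=c\eta$, where $c>0$ and $\eta$ is a cutoff supported in $(0,2)$ with $\eta(1)=1$. Let $\chi=1$ near $[0,2]$. For $0\le\epsilon\le1$, consider
\begin{equation}\label{slow}
\epsilon y_t+y_{zzz}+ay_z+\chi yy_z=0,\qquad(y,y_z,y_{zz})(0,t)=(0,0,\varphi(t)).
\end{equation}
We repeat the construction with $s$ replaced by $\epsilon s$ in the definition of $g$. We also replace $L$ by $2L$, which is allowed because $\varphi$ is of Gevrey class $2$.

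The proof of Lemma \ref{gest} gives $|\partial_z^mg|\lesssim e^N$ for $m=0,1,2$, uniformly in $\epsilon$. The contraction of Step 1 at $x_0=0$, now in the norms $|\cdot|_w$, gives a solution $y^\epsilon$ of \eqref{slow} for $z$ near $0$. It is real for real $z$ and vanishes for $t$ near $0$, as in Lemma \ref{formal}(a). Steps 2--4 apply at every $t\in[0,1]$, with $\epsilon\partial_t$ in place of $\partial_t$. They give
\[
y^\epsilon=12\,\partial_z(\partial_zD^\epsilon/D^\epsilon),
\]
where $D^\epsilon$ is holomorphic in $z\in2\Omega$ and smooth in $t$. The bound \eqref{Aj} is uniform in $\epsilon$. By dominated convergence, $D^\epsilon\to D^0$ uniformly on $\overline\Omega\times[0,1]$ as $\epsilon\to0$.

For $\epsilon=0$ and fixed $t$, we have $y^0=0$ if $\varphi(t)=0$. Otherwise
\[
(y^0_z)^2=2\varphi(t)y^0-a(y^0)^2-\tfrac13(y^0)^3.
\]
This cubic has three simple real roots, the middle one being $0$. So $y^0(\cdot,t)$ is a nonconstant elliptic function that is bounded on the real axis. It follows that $D^0$ has no zero on $\overline I\times[0,1]$.

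At $t=1$ write $y^0=c^{1/2}U(c^{1/4}z)$. Then $(U')^2=2U-ac^{-1/2}U^2-\frac13U^3$, and the period lattice of $U$ converges to a nondegenerate lattice as $c\to\infty$. Every period parallelogram contains a pole. We can therefore fix $c$ so large that $D^0(\cdot,1)$ has a zero in $\Omega$.

For small $\epsilon>0$, the function $D^\epsilon$ has no zero on $\overline I\times[0,1]$, while $D^\epsilon(\cdot,1)$ has a zero in $\Omega$ by Hurwitz's theorem. By analytic continuation, $y^\epsilon$ is a smooth real solution of \eqref{slow} on $\overline I\times[0,1]$. Then $y(x,t)=y^\epsilon(x,\epsilon t)$ solves \eqref{KDV} with $T=1/\epsilon$ and $h=y(-L,\cdot)$, and $y(\cdot,T)$ has a pole in $\Omega$. This proves (ii). \qed

\section{Proof of Corollary \ref{cor}}\label{s7}
Choose $L'\in(L,R)$. The closed hexagon associated with $L'$ lies in the disc $|z|<R$. So $f$ belongs to the corresponding space $E_1$, with norm $\lesssim\sup|f|$. Step 1 or Step 5 of Section \ref{s5} gives a solution $u$ on $(-L',0)$ that starts from rest, equals $f$ at time $T$, and belongs to the space $\Z$ associated with $L'$.

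The restriction of $u$ to $\overline I$ is a smooth solution of \eqref{KDV} with $h=u(-L,\cdot)$, and
\[
e^{\frac{\sqrt3}2(L'-L)|\tau|^{1/3}}\,\wt h\in L^2(\R).
\]
Fourier inversion gives $|h^{(n)}(t)|\le C^{n+1}(n!)^3$ on $[0,T]$. \qed

\end{document}
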